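\documentclass[letterpaper]{article}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{claim}{Claim}
\newenvironment{pf}{\par\noindent{\bf Proof.}}{\hfill$\Box$\par\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}

\title{On Halving Hyperplanes, Short Fences, and Maximal Sections in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K\subset\R^d$ be a set of given volume. A \emph{fence} is a hypersurface
that divides $K$ into two parts of prescribed volumes. Santal\'o asked whether the
disk has the longest shortest halving chord among convex regions of given area,
and P\'olya posed the same problem for curved fences. In the plane, the first answer is
no and the second is yes.

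We prove that both answers are yes in every sufficiently high dimension, even
without convexity. This follows from a sharp inequality. Take the largest
hyperplane section of $K$ in each direction; then the mean square of these sections
is maximal for the ball, and only for the ball. In particular, the unit ball
is the smallest set that contains a unit $(d-1)$-dimensional disk in every direction.
The proof combines rearrangement inequalities for Riesz energies with a
transport inequality on the sphere. We also prove the convex body
isoperimetric conjecture for each fixed volume fraction in high dimensions.

\vspace{1em}
\noindent{\em Key words:} convex geometry, halving chord, halving hyperplane,
shortest fence, relative isoperimetric inequality, Kakeya problem, stability
\end{abstract}

\section{Introduction}

Consider a convex region of area $A$ in the plane. Let $h$ be the length of a
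shortest chord that halves its perimeter, and let $h_{\rm area}$ be the length of a shortest
chord that halves its area. The quantity $h$ determines the geometric
dilation of the boundary curve, which equals the perimeter divided by $2h$. This led
Dumitrescu, Ebbers-Baumann, Gr\"une, Klein and Rote~\cite{degkr} to ask how small
$A$ can be for a given~$h$, and to discuss Santal\'o's question whether
$A\ge(\pi/4)h_{\rm area}^2$; see also \cite[Section~A26]{cfg}.

In the plane, the disk is optimal for neither problem. The equilateral
triangle has $A\approx0.770\,h^2$, and Auerbach's rounded triangle~\cite{auerbach}
has $A\approx0.7755\,h_{\rm area}^2$, whereas $\pi/4\approx0.785$. Fusco and
Pratelli~\cite{fp} proved that the rounded triangle has the least area among convex curves
of constant halving distance. Esposito, Ferone, Kawohl, Nitsch and
Trombetti~\cite{efknt} proved that it is the extremal set for Santal\'o's question.
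If we drop the halving condition and only require a chord of given length in every
direction, we arrive at Kakeya's problem. The convex minimizer is then a
triangle~\cite{pal}, and without convexity the area can be zero~\cite{besicovitch}.

The disk does win if the fence may be curved. This was P\'olya's
problem~\cite{polya}, also solved in~\cite{efknt}. The \emph{convex body
isoperimetric conjecture} of Wichiramala~\cite{berry} predicts the same in every
dimension and for every volume fraction: among convex bodies of given volume, the
ball should be the most expensive one to cut.

In higher dimensions, Busemann's inequality~\cite{busemann} shows that the sections
through a \emph{fixed point} are on average largest for the ball. This settles the halving
problems for centrally symmetric bodies. In general, however, the halving
hyperplanes have no common point, and the planar examples exploit exactly this. For convex bodies
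one can compare with the sections through the centroid, at the cost of a constant
factor~\cite{mm}. For arbitrary sets in dimension $d\ge3$, the work of
Marstrand~\cite{marstrand}, Falconer~\cite{falconer}, and Oberlin and Stein~\cite{os}
bounds the largest section in an average direction in terms of the volume, but not with
the best constant. We are not aware of a sharp result for general convex bodies in
any dimension $d\ge3$.

We show that the planar counterexamples have no analog in high dimensions. Let
$M_K(u)$ be the largest area of a section of $K$ orthogonal to the unit vector~$u$.
Our main result, Theorem~\ref{main-thm}, says that there is a $d_0$ such that
\[
  \E_u\,M_K(u)^2\ \le\ \E_u\,M_{B_K}(u)^2
\]
for all $d\ge d_0$ and all measurable $K\subset\R^d$ of finite positive volume. Here $B_K$ is a ball of the same
volume, and $\E_u$ is the mean over all directions. Equality holds only for balls.
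Since $M_K$ bounds \emph{every} section, this solves the problems of Santal\'o,
P\'olya and Kakeya, and the perimeter-halving problem of~\cite{degkr}, in all
dimensions $d\ge d_0$. We do not obtain an explicit value of $d_0$.

In Section~\ref{energy-sec} we express Sobolev norms of the section functions by
Riesz energies. Bounding $M_K$ by such norms is the method of~\cite{falconer,os}; for
the use of rearrangement with plane transforms see~\cite{bl}. In
Section~\ref{stability-sec} we choose the norm so that almost nothing is lost for a
Gaussian section function. This shows that a set which competes with the ball has almost all of
its volume in a thin ring. The geometric fact behind it is that typical marginals
in high dimensions are nearly Gaussian~\cite{sudakov,df}.

This argument cannot give the exact constant. In Section~\ref{projection-sec} we
therefore compare $K$ with a suitably centered ball, an idea that goes back to
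Weinberger~\cite{weinberger}. The key estimate shows that the gain from moving
hyperplanes away from the center is of smaller order than the loss in the central
sections. Section~\ref{main-sec} contains the main theorem and its consequences. In
Section~\ref{fraction-sec} we replace hyperplanes by spheres and prove the convex body
isoperimetric conjecture for each fixed volume fraction in high dimensions.

\section{Basic Definitions and Properties}\label{basic-sec}

We write $B$ for the unit ball of $\R^d$, $\kappa_d$ for its volume, and $\sigma$
for the uniform probability measure on the sphere $S^{d-1}$. Volume is denoted by
$|K|$, and \emph{area} means $(d-1)$-dimensional measure. Thus
\[
  M_K(u)=\sup_{t\in\R}\ {\rm area}\,\bigl(K\cap\{x\cdot u=t\}\bigr).
\]
The dimension $d$ is always large. The letters $C,c$ denote positive constants
that depend neither on $d$ nor on~$K$.

Until Section~\ref{main-sec}, $K$ is an open set with $|K|=\kappa_d$. Let $\mu$
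and $\mu_B$ be the uniform probability measures on $K$ and $B$, and put
\[
  \nu=\mu-\mu_B .
\]
This signed measure has total mass zero. It is nonpositive inside $B$ and
nonnegative outside. Writing $r=|x|$, we define the \emph{deficit} of $K$ by
\begin{equation}\label{deficit-equ}
  D=\int\Bigl|1-\frac1r\Bigr|\dd|\nu|=-\int\frac1r\dd\nu .
\end{equation}
Since $\min(1,|r-1|)\le2|1-1/r|$, we have
\begin{equation}\label{radial-equ}
  \int\min(1,|r-1|)\dd|\nu|\le2D .
\end{equation}
The function $\Psi(z)=\int e^{-|x-z|^2/2}\dd\mu(x)$ is smooth and positive, and it tends to zero at
infinity. We call $K$ \emph{centered} if $\Psi$ is maximal at the origin. Every $K$
has a centered translate, and a centered set satisfies
\begin{equation}\label{center-equ}
  \int x\,e^{-r^2/2}\dd\mu=0 .
\end{equation}

Let $f_u$ be the density of $\sqrt d\,x\cdot u$ under $\mu$. For a finite signed
measure $\lambda$ put
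\[
  \hat\lambda_u(\xi)=\int e^{i\xi\sqrt d\,x\cdot u}\dd\lambda(x).
\]
Lemma~\ref{energy-lem} will show that $(1+|\xi|)\hat\mu_u$ is integrable for almost every $u$. Then
$f_u$ has a continuously differentiable version, whose maximum we call $m(u)$. The section areas of an open set
are lower semicontinuous in $t$, by Fatou's lemma. Hence
\begin{equation}\label{Mm-equ}
  M_K(u)\le\kappa_d\sqrt d\;m(u).
\end{equation}
For the ball, the density is
\[
  b(t)=b_0\,(1-t^2/d)_+^{(d-1)/2},\qquad
  b_0=\frac{\kappa_{d-1}}{\kappa_d\sqrt d}\ \longrightarrow\ \frac1{\sqrt{2\pi}}
  \quad(d\to\infty).
\]
We also need the density $p(t)=p(0)(1-t^2/d)_+^{(d-3)/2}$ of $\sqrt d\,u_1$ under
$\sigma$. For fixed $x\neq0$ and random $u$, the variable $\sqrt d\,x\cdot u$ has density
$p(t/r)/r$. In particular, $b_0=p(0)\int r^{-1}\dd\mu_B=p(0)\,d/(d-1)$.

We use two known inequalities. For $0<\alpha<d$, the \emph{Riesz energy} of $\lambda$ is
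\[
  J_\alpha(\lambda)=\iint|x-y|^{-\alpha}\dd\lambda(x)\dd\lambda(y).
\]
Riesz's rearrangement inequality~\cite[Chapter~3]{ll} and its elementary
one-point version give
\begin{equation}\label{riesz-equ}
  J_\alpha(\mu)\le J_\alpha(\mu_B),\qquad
  \int|x-y|^{-\alpha}\dd\mu(y)\le\frac d{d-\alpha}\quad\text{for all }x.
\end{equation}
The second tool is Talagrand's transport inequality on the sphere, proved by Otto and
Villani~\cite{ov}. For every probability density $\rho$ on $S^{d-1}$ there is a pair
of random vectors $X,Y$ with distributions $\rho\sigma$ and $\sigma$ such that
\begin{equation}\label{transport-equ}
  \E|X-Y|^2\le\frac2{d-2}\int\rho\log\rho\dd\sigma .
\end{equation}

\section{Section Functions and Energies}\label{energy-sec}

Let $Z$ be a standard Gaussian vector in $\R^d$, and let $R=|Z|/\sqrt d$. For
fixed $\alpha$ we have $\E R^{-\alpha}\to1$ as $d\to\infty$. For $s>0$, the
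\emph{Gaussian energy} of $\lambda$ is
\[
  G_s(\lambda)=\iint e^{-s|x-y|^2/2}\dd\lambda(x)\dd\lambda(y)
  =\E\,\Bigl|\int e^{i\sqrt s\,Z\cdot x}\dd\lambda(x)\Bigr|^2 .
\]
The second formula shows that $G_s^{1/2}$ is a seminorm.

\begin{lem}\label{energy-lem}
For every real $\alpha<d$,
\[
  \E_u\int_\R|\hat\lambda_u(\xi)|^2|\xi|^{\alpha-1}\dd\xi
  =\frac1{\E R^{-\alpha}}\int_0^\infty G_s(\lambda)\,s^{\alpha/2-1}\dd s .
\]
If $0<\alpha<d$ and $\lambda$ has a bounded density, both sides are equal to
$\gamma_\alpha J_\alpha(\lambda)$, where
$\gamma_\alpha=2^{\alpha/2}\Gamma(\alpha/2)/\E R^{-\alpha}$.
\end{lem}
\begin{pf}
We have $Z=\sqrt d\,Ru$, with $u$ uniform and independent of $R$. Hence
$G_s(\lambda)=\E_R\E_u|\hat\lambda_u(\sqrt sR)|^2$. The substitution $\xi=\sqrt sR$
gives the first identity, because $|\hat\lambda_u|$ is even. The second one follows from
$\int_0^\infty e^{-sz^2/2}s^{\alpha/2-1}\dd s=2^{\alpha/2}\Gamma(\alpha/2)z^{-\alpha}$.
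\end{pf}

Rearrangement also bounds the energy of $\nu$ linearly in the deficit.

\begin{lem}\label{seven-lem}
$\;J_7(\nu)\le CD$.
\end{lem}
\begin{pf}
The potential $V(x)=\int|x-y|^{-7}\dd\mu_B(y)$ depends only on $r$. By
(\ref{riesz-equ}), it is bounded by $d/(d-7)$ and its gradient is bounded by
$7d/(d-8)$. Thus $|V(r)-V(1)|\le C\min(1,|r-1|)$. From
\[
  J_7(\mu_B)\ge J_7(\mu)=J_7(\mu_B)+2\int V\dd\nu+J_7(\nu)
\]
and (\ref{radial-equ}) we obtain $J_7(\nu)\le-2\int(V-V(1))\dd\nu\le CD$.
\end{pf}

\section{Stability Result for Sets with Large Sections}\label{stability-sec}

This section shows that a set whose maximal sections are almost as large as those
of the ball has small deficit. We consider a sequence of sets $K$ in dimensions
$d\to\infty$, and we omit the index. Let $x$ and $y$ be independent random points
of~$K$.

\begin{lem}\label{distance-lem}
If $\liminf\E_u m(u)^2/b_0^2\ge1$, then $|x-y|\to\sqrt2$ in probability.
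\end{lem}
\begin{pf}
The conclusion holds for the ball. The energies $J_{\alpha+1}(\mu_B)$ are bounded by
(\ref{riesz-equ}), so uniform integrability gives $J_\alpha(\mu_B)\to2^{-\alpha/2}$ for every fixed $\alpha>0$.
Therefore
\[
  \gamma_{2k+1}J_{2k+1}(\mu_B)\ \longrightarrow\ \Gamma(k+\tfrac12)=\int\xi^{2k}e^{-\xi^2}\dd\xi .
\]
Fix $n\ge1$, and let $W_n(\xi)=\sum_{k=0}^n\xi^{2k}/(2^kk!)\le e^{\xi^2/2}$. Fourier
inversion gives $2\pi m(u)\le\int|\hat\mu_u|$. By the Cauchy--Schwarz inequality and
Lemma~\ref{energy-lem},
\[
  4\pi^2\,\E_um(u)^2\le\int\frac{\mathrm{d}\xi}{W_n(\xi)}\cdot
  \sum_{k=0}^n\frac{\gamma_{2k+1}J_{2k+1}(\mu)}{2^kk!}.
\]
All coefficients are positive, so we may apply (\ref{riesz-equ}) to the terms with $k\ge1$.
For the ball, the sum tends to $\int W_ne^{-\xi^2}\dd\xi\le\sqrt{2\pi}$. Since
$4\pi^2b_0^2\to2\pi$, we get
\[
  2\pi\le\int\frac{\mathrm{d}\xi}{W_n(\xi)}\cdot
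  \Bigl(\sqrt{2\pi}-\limsup\gamma_1\bigl(J_1(\mu_B)-J_1(\mu)\bigr)\Bigr).
\]
As $n\to\infty$, the integral tends to $\sqrt{2\pi}$. Hence $J_1(\mu)\to2^{-1/2}$. The
variance of $1/|x-y|$ is at most $J_2(\mu_B)-J_1(\mu)^2$, and this tends to zero.
\end{pf}

\begin{lem}\label{ring-lem}
If the sets $K$ are centered and $|x-y|\to\sqrt2$ in probability, then $D\to0$.
\end{lem}
\begin{pf}
Fix $n$. Let $x,x_1,\dots,x_n$ be independent random points of $K$, and let $z$ be the
mean of $x_1,\dots,x_n$. Then
\[
  |x-z|^2=\frac1n\sum_i|x-x_i|^2-\frac1{2n^2}\sum_{i,j}|x_i-x_j|^2
  \ \longrightarrow\ 1+\frac1n
\]
in probability. Thus $\Psi(0)\ge\E\Psi(z)\to e^{-(1+1/n)/2}$. As $n$ was arbitrary,
$\liminf\Psi(0)\ge e^{-1/2}$. By the signs of $\nu$,
\[
  \int\bigl|e^{-r^2/2}-e^{-1/2}\bigr|\dd|\nu|=\int e^{-r^2/2}\dd\mu_B-\Psi(0)\ \longrightarrow\ 0 .
\]
For $r\ge1/2$, the integrand is at least $c|1-1/r|$. The region $r<1/2$ contributes at
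most $\int_{r<1/2}r^{-1}\dd\mu_B\le2^{2-d}$ to $D$.
\end{pf}

\section{Radial Projection and Its Moments}\label{projection-sec}

Lemma~\ref{seven-lem} has the right order $D$, but its constant is not small. We now
improve it for centered sets. Let $\rho$ be the density of $\omega=x/r$ under $\mu$ with respect to $\sigma$.
Then $\nu^\circ=(\rho-1)\sigma$ is the radial projection of $\nu$ to the sphere. Put
\[
  T_j=\Bigl\|\int\omega^{\otimes j}\dd\nu^\circ\Bigr\|,\qquad\text{so that}\qquad
  T_j^2=\iint(\omega\cdot\omega')^j\dd\nu^\circ\dd\nu^\circ .
\]
Here $\|\cdot\|$ is the Euclidean norm on tensors. Clearly $T_0=0$.

\begin{lem}\label{moment-lem}
If $K$ is centered and $D\le1/4$, then $T_j^2\le Cj^2D\,(D+1/d)$ for all $j\ge1$.
\end{lem}
\begin{pf}
For $j=1$ we use the centering. Equation (\ref{center-equ}) also holds for $\mu_B$, and hence for
$\nu$. Therefore
\[
  e^{-1/2}\int\omega\dd\nu^\circ=\int\omega\,\bigl(e^{-1/2}-re^{-r^2/2}\bigr)\dd\nu .
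\]
The bracket is at most $\min(1,|r-1|)$ in absolute value, so $T_1\le CD$ by
(\ref{radial-equ}).

For $j\ge2$ we first bound the entropy of a truncation of $\rho$. In the coordinates
$\tau=r^d$ and $\omega$, the normalized volume element is $\mathrm{d}\tau\dd\sigma$.
The ray in direction $\omega$ meets $K$ in a set of $\tau$-length $\rho(\omega)$. The
weight $|1-\tau^{-1/d}|$ in (\ref{deficit-equ}) grows with the distance from $\tau=1$ on
either side. Hence
\[
  D\ge\int\!\!\int_1^{\rho(\omega)}(1-\tau^{-1/d})\dd\tau\dd\sigma .
\]
The weight is at least $|\log\tau|/(2d)$ for $\tau\le e^d$, and at least $1/2$ for
$\tau\ge e^d$. With $\rho_1=\min(\rho,e^d)$ and $\eps=\int(\rho-\rho_1)\dd\sigma$, this gives
\[
  D\ge\frac1{2d}\int(\rho_1\log\rho_1-\rho_1+1)\dd\sigma+\frac\eps2 .
\]
So $\eps\le2D\le1/2$ and $\int\rho_1\log\rho_1\dd\sigma\le2dD-\eps$. Since
$-\log(1-\eps)\le\eps/(1-\eps)$, the probability density $\tilde\rho=\rho_1/(1-\eps)$ satisfies
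\[
  \int\tilde\rho\log\tilde\rho\dd\sigma\le4dD,\qquad
  \int|\rho-\tilde\rho|\dd\sigma\le2\eps\le4D .
\]
By (\ref{transport-equ}) there are $X,Y$ with distributions $\tilde\rho\sigma$ and
$\sigma$ such that $W^2:=\E|X-Y|^2\le CD$. Put
$\tilde T_j=\|\E(X^{\otimes j}-Y^{\otimes j})\|$. Then $T_j\le\tilde T_j+4D$.

Both matrices $\E XX^{\sf T}$ and $\E YY^{\sf T}=I/d$ have operator norm at most
$\Theta=1/d+\tilde T_2$. We write
\[
  X^{\otimes j}-Y^{\otimes j}=\sum_{i=1}^jX^{\otimes(i-1)}\otimes(X-Y)\otimes Y^{\otimes(j-i)} .
\]
Since $j\ge2$, each term can be reordered as $U\otimes U'$, where $U$ is $X$ or
$Y$, and $\|U'\|=|X-Y|$. Let $P$ be a tensor of norm one, regarded as a matrix whose rows
are indexed by the first factor. Then
\[
  \E\langle P,U\otimes U'\rangle=\E\langle P^{\sf T}U,U'\rangle
  \le\bigl(\E\|P^{\sf T}U\|^2\bigr)^{1/2}\,W\le\sqrt\Theta\,W .
\]
Hence $\tilde T_j\le j\sqrt\Theta\,W$. For $j=2$ this gives
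$\tilde T_2\le2W^2+\Theta/2$, that is, $\Theta\le2/d+4W^2$. We conclude that
$\tilde T_j^2\le j^2W^2(2/d+4W^2)$ for all $j\ge2$.
\end{pf}

We measure the difference between the section functions of $K$ and $B$ by
\[
  N(u)^2=\int_\R|\hat\nu_u(\xi)|^2(1+\xi^2)^2\dd\xi .
\]
The next lemma is the key estimate. Its right side is much smaller than $D$ when
$D$ is small and $d$ is large.

\begin{lem}\label{key-lem}
If $K$ is centered and $D\le1/4$, then
\[
  \E_uN(u)^2\le C\int_0^\infty G_s(\nu)\,(1+s)^2s^{-1/2}\dd s\le C\,D\,(D+1/d)^{2/11}.
\]
\end{lem}
\begin{pf}
The first inequality is Lemma~\ref{energy-lem} with $\alpha=1,3,5$. On the sphere we have
$e^{-s|\omega-\omega'|^2/2}=e^{-s}e^{s\,\omega\cdot\omega'}$. Thus
Lemma~\ref{moment-lem} gives
\begin{equation}\label{sphere-equ}
  G_s(\nu^\circ)=e^{-s}\sum_{j\ge1}\frac{s^j}{j!}\,T_j^2\le C\,s(1+s)\,D\,(D+1/d).
\end{equation}
The difference of the unit masses at $x$ and $x/r$ has Gaussian energy
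$2-2e^{-s(r-1)^2/2}$. By the triangle inequality,
\begin{equation}\label{project-equ}
  G_s(\nu-\nu^\circ)^{1/2}\le\int\min\bigl(\sqrt2,\sqrt s\,|r-1|\bigr)\dd|\nu|
  \le2\sqrt{2+s}\;D .
\end{equation}
Together, these estimates show that $G_s(\nu)\le C(1+s)^2D(D+1/d)$.

We use this bound for $s\le S$, where $S\ge1$. For $s>S$ we use
$(1+s)^2s^{-1/2}\le4s^{5/2}/S$ and
\[
  \int_0^\infty G_s(\nu)s^{5/2}\dd s=2^{7/2}\Gamma(7/2)J_7(\nu)\le CD,
\]
which holds by Lemmas~\ref{energy-lem} and~\ref{seven-lem}. So the integral in the statement is at
most $CD\bigl(S^{9/2}(D+1/d)+1/S\bigr)$. Choose $S=(D+1/d)^{-2/11}$.
\end{pf}

\section{Sharp Upper Bound on Maximal Sections}\label{main-sec}

Let $K$ now be any measurable set of finite positive volume, and let $B_K$ be the ball of
the same volume around the origin. The \emph{asymmetry}
\[
  a(K)=\min_z\frac{|K\setminus(z+B_K)|}{|K|}
\]
vanishes exactly if $K$ is a ball up to a null set. If sections or $M_K$ fail to be measurable,
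we use outer measure and the upper integral.

\begin{thm}\label{main-thm}
There is a $d_0$ such that for all $d\ge d_0$, every measurable set $K\subset\R^d$ of
finite positive volume satisfies
\[
  \E_u\,M_K(u)^2\le\Bigl(1-\frac{a(K)^2}{8d}\Bigr)\,
  \kappa_{d-1}^2\Bigl(\frac{|K|}{\kappa_d}\Bigr)^{2(d-1)/d}.
\]
\end{thm}
\begin{pf}
The plan is to bound the maximal section by the central section plus an error of order
$N(u)^2$. On average, the central sections lose a fixed multiple of $D$. By
Lemma~\ref{key-lem}, the error cannot make up for this loss.

We can approximate $K$ in volume by open supersets, whose sections are at least as large.
So we may assume that $K$ is open, centered, and of volume~$\kappa_d$. By (\ref{Mm-equ}), it
suffices to prove
\begin{equation}\label{goal-equ}
  \E_um(u)^2\le b_0^2\,\bigl(1-a(K)^2/(8d)\bigr).
\end{equation}

Put $g_u=f_u-b$. Fourier inversion and the Cauchy--Schwarz inequality show that
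$|g_u|$ and $|g_u'|$ are bounded by $N(u)$. Let $t\in\R$ and $y=\min(1,|t|)$. Since
$b(t)\le b_0e^{-t^2/4}\le b_0(1-y^2/5)$, we have
\[
  f_u(t)\le b_0-\frac{b_0y^2}5+g_u(0)+2N(u)y\le b_0+g_u(0)+\frac{5N(u)^2}{b_0}.
\]
Moreover, $|m(u)-b_0|\le N(u)$. Hence
\begin{equation}\label{pointwise-equ}
  m(u)^2=b_0^2+2b_0(m(u)-b_0)+(m(u)-b_0)^2\le b_0^2+2b_0\,g_u(0)+11N(u)^2 .
\end{equation}
The value $g_u(0)$ is the limit of $\nu\{|\sqrt d\,x\cdot u|\le\delta\}/(2\delta)$ as
$\delta\to0$. By dominated convergence and (\ref{deficit-equ}),
\[
  \E_u\,g_u(0)=p(0)\int\frac1r\dd\nu=-\frac{d-1}d\,b_0D .
\]
If $D\le1/4$, then (\ref{pointwise-equ}) and Lemma~\ref{key-lem} yield
\[
  \E_um(u)^2\le b_0^2\Bigl(1-\frac32D\Bigr)+CD\,(D+1/d)^{2/11}.
\]
Thus there is an absolute $\eps_0\in(0,1/4]$ such that
\begin{equation}\label{local-equ}
  \E_um(u)^2\le b_0^2\,(1-D)\qquad\text{whenever } D\le\eps_0\text{ and }d\ge1/\eps_0 .
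\end{equation}

The set $K\setminus B$ has normalized volume at least $a(K)$. In the coordinate
$\tau=r^d$, its contribution to $D$ is smallest if it is a ring adjacent to $B$. Therefore
\[
  D\ge\int_1^{1+a(K)}(1-\tau^{-1/d})\dd\tau\ge\int_1^{1+a(K)}\frac{\tau-1}{4d}\dd\tau
  =\frac{a(K)^2}{8d}.
\]
This proves (\ref{goal-equ}) if $D\le\eps_0$.

It remains to treat $D>\eps_0$. There is an $\eta>0$ such that, for all
large $d$, every centered set with $D>\eps_0$ has $\E_um(u)^2\le(1-\eta)b_0^2$. Indeed,
otherwise we would find a sequence that contradicts Lemmas~\ref{distance-lem}
and~\ref{ring-lem}. Since $a(K)\le1$, this gives (\ref{goal-equ}) as soon as $d\ge1/(8\eta)$.
\end{pf}

Some restriction on the dimension is necessary. The inequality fails in the plane by the
examples of the introduction, and Appendix~\ref{three-sec} shows that it fails for $d=3$.

The following consequence is immediate. It applies, in particular, to every set that
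contains a $(d-1)$-dimensional disk of radius $\ell$ in every direction.

\begin{cor}\label{kakeya-cor}
Let $d\ge d_0$ and $\ell>0$. Suppose that a measurable set $K\subset\R^d$ has a hyperplane section of
area at least $\kappa_{d-1}\ell^{d-1}$ in every direction. Then
$|K|\ge\kappa_d\ell^d$. Equality holds only if $K$ is a ball up to a null set.
\end{cor}

A convex body has, in every direction, a hyperplane that halves its volume and one that
halves its surface area. This gives the answers to Santal\'o's question and to its
perimeter version.

\begin{cor}\label{santalo-cor}
Let $d\ge d_0$. Among convex bodies of given volume in $\R^d$, the ball is the unique maximizer of
the smallest section by a hyperplane that halves the volume. The same holds for
hyperplanes that halve the surface area.
\end{cor}

For an open set $K$ of finite volume and $0<v<1$, let $I_K(v)$ be the least area of a fence that cuts
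off the fraction $v$. Formally, this is the infimum of the relative perimeter in $K$ over all
subsets of volume $v|K|$. For a convex body we use its interior. In a ball, the optimal fences are
known~\cite{bs,ros}. They are the equatorial disks for $v=1/2$, and otherwise the spherical caps that meet the
boundary orthogonally. Every hyperplane section is a fence, so we
obtain the solution of P\'olya's problem.

\begin{cor}\label{polya-cor}
Let $d\ge d_0$, and let $K\subset\R^d$ be open with $|K|=\kappa_d$. Then
$I_K(1/2)\le I_B(1/2)$. Equality holds only if $K$ is a ball up to a null set.
\end{cor}

\section{Fences for Other Volume Fractions}\label{fraction-sec}

For $v\ne1/2$, flat fences are not optimal in the ball, so hyperplanes cannot give a sharp
bound. We use concentric spheres instead.

\begin{thm}\label{fraction-thm}
For every $v\in(0,1)$ there is a $d_1(v)$ with the following property. If
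$d\ge d_1(v)$ and $K\subset\R^d$ is a convex body of volume $\kappa_d$ that is not a
ball, then $I_K(v)<I_B(v)$.
\end{thm}
\begin{pf}
By Corollary~\ref{polya-cor} and the symmetry $v\leftrightarrow1-v$, we may assume $v<1/2$.
Suppose that $I_K(v)\ge I_B(v)$ along a sequence of convex bodies in dimensions
$d\to\infty$, none of which is a ball. We will show that $D\to0$, and then expand the area of a
spherical fence to first order. Constants may now depend on $v$, and limits refer to
the sequence.

Let $\varphi$ be the standard normal density, let $\bar\Phi(z)=\int_z^\infty\varphi$, and
define $t_0>0$ by $\bar\Phi(t_0)=v$. Consider
\[
  Y_u(x)=\sqrt d\,x\cdot u-t\,r^2/2 .
\]
The level sets of $Y_u$ are concentric spheres, and the one at level $y_0=t/2$ is
orthogonal to $\partial B$. Choose $t=t(d)$ so that $\mu_B\{Y_u>y_0\}=v$. Under $\mu_B$ we have
$r\to1$, and $\sqrt d\,x\cdot u$ is asymptotically normal. Hence $t\to t_0$.

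Let $q$ and $q+e_u$ be the densities of $Y_u$ under $\mu_B$ and $\mu$. We have
$|\nabla Y_u|=\sqrt d\,w(Y_u)$ with $w(y)=\sqrt{1-2ty/d}$. The coarea formula and lower
semicontinuity show that the fence $\{Y_u=y\}$ in $K$ has area at most
\begin{equation}\label{coarea-equ}
  \kappa_d\sqrt d\;w(y)\,\bigl(q(y)+e_u(y)\bigr),
\end{equation}
provided that $e_u$ is continuous. For the ball we get
$I_B(v)=\kappa_d\sqrt d\,w(y_0)q(y_0)$.

The derivatives of $p$ up to order eight are bounded in $L^1$, uniformly in $d$. So its
Fourier transform satisfies
\begin{equation}\label{decay-equ}
  |\hat p(\xi)|\le C(1+|\xi|)^{-8}.
\end{equation}
It follows that $|\hat q(\xi)|\le\int|\hat p(\xi r)|\dd\mu_B\le C(1+|\xi|)^{-8}$. Thus $q$
converges to $\varphi(\cdot+t_0/2)$ uniformly, together with its first two derivatives. In
particular, $w(y_0)q(y_0)\to\varphi(t_0)$.

\begin{claim}\label{small-clm}
After centering and passing to a subsequence, we have $D\to0$, $0\in K$, and
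$\int r^4\dd\mu\le C$.
\end{claim}
\begin{pf}
Put the origin at the centroid for the moment. Hyperplanes are fences, so for every
$u$ the value of $f_u$ at its upper $v$-quantile is at least $\varphi(t_0)-o(1)$. The
density $f_u$ is log-concave, so its variance is at most $C/(\max f_u)^2$. Hence the
covariance matrix of $\mu$ has operator norm at most $C/d$.

Klartag~\cite{klartag} proved that the Poincar\'e constant of a log-concave measure on
$\R^d$ is at most $C\log d$ times the operator norm of its covariance matrix. So the
variance of $r$ tends to zero. Since $\int r^2\dd\mu\le C$, we can pass to a subsequence along which $r$ tends in
probability to a number $r_0$. We have $r_0\ge1$, because $\mu\{r\le s\}\le s^d$. Independent
points satisfy $\E(x\cdot y)^2\le C/d$, and so $|x-y|\to\sqrt2\,r_0$ in probability.

Since $\hat p(\xi)\to e^{-\xi^2/2}$ locally uniformly, we obtain
\[
  \E_u\bigl|\hat\mu_u(\xi)-e^{-r_0^2\xi^2/2}\bigr|^2
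  =\E\,\hat p(\xi|x-y|)-2e^{-r_0^2\xi^2/2}\,\E\,\hat p(\xi r)+e^{-r_0^2\xi^2}\ \longrightarrow\ 0 .
\]
Thus, for suitable directions $u$, the distributions with densities $f_u$ converge weakly to a normal
distribution with variance $r_0^2$. By log-concavity, the densities converge locally
uniformly. The values at the upper $v$-quantile give $\varphi(t_0)/r_0\ge\varphi(t_0)$, so
$r_0=1$.

Now center $K$. Lemma~\ref{ring-lem} gives $D\to0$, and (\ref{center-equ}) and
convexity give $0\in K$. Finally, $\mu\{r\le2\}\to1$, so $r$ has uniformly exponential
tails by Borell's lemma~\cite{borell}.
\end{pf}

Let $\hat e_u$ be the Fourier transform of $e_u$, and put
\[
  N_1(u)=\int|\hat e_u(\xi)|\,(|\xi|^{-1}+|\xi|)\dd\xi .
\]
As $\int e_u=0$, Fourier inversion shows that $|e_u|$, $|e_u'|$ and $|\int_y^\infty e_u|$ are all
bounded by $N_1(u)$. The following analog of Lemma~\ref{key-lem} is proved in
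Appendix~\ref{sphere-sec}.

\begin{claim}\label{error-clm}
$\;\E_uN_1(u)^2=o(D)$.
\end{claim}

Suppose that $N_1(u)\le c$ for a sufficiently small constant $c$. The level $y$ with
$\mu\{Y_u>y\}=v$ satisfies $\int_{y_0}^yq=\int_y^\infty e_u$. Hence $y-y_0=O(N_1)$ and
\[
  q(y_0)(y-y_0)=\int_{y_0}^\infty e_u+O(N_1^2).
\]
Expanding (\ref{coarea-equ}) at $y_0$ gives
\[
  0\le\frac{I_K(v)-I_B(v)}{\kappa_d\sqrt d}\le L(u)+CN_1(u)^2,
\]
where
\[
  L(u)=w(y_0)\,e_u(y_0)-H\int_{y_0}^\infty e_u,\qquad
  H=-\frac{(wq)'(y_0)}{q(y_0)}\ \longrightarrow\ t_0 .
\]
If $N_1(u)>c$, then $|L(u)|\le CN_1(u)\le CN_1(u)^2$. So $L\ge-CN_1^2$ in both cases, and
Claim~\ref{error-clm} implies $\E_uL\ge-o(D)$. Since $K$ is not a ball, we have $D>0$, and
the next claim gives a contradiction.

\begin{claim}\label{linear-clm}
$\;\E_uL(u)\le-cD$ for large $d$.
\end{claim}
\begin{pf}
Averaging over $u$ gives $\E_uL=\int(\Lambda(r)-\Lambda(1))\dd\nu$, where
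\[
  \Lambda(r)=w(y_0)\,\frac{p(z)}r-H\int_z^\infty p,\qquad z=t\,\frac{1+r^2}{2r}.
\]
These functions converge uniformly on $[1/2,\infty)$, and with their derivatives on $[1/2,2]$, to
\[
  \Lambda_0(r)=\frac{\varphi(z)}r-t_0\bar\Phi(z),\qquad z=t_0\,\frac{1+r^2}{2r}\ge t_0 .
\]
The function $\varphi(z)-t_0\bar\Phi(z)$ decreases strictly to zero for $z\ge t_0$. Hence
$\Lambda_0(r)<\Lambda_0(1)$ for all $r>1$, and also in the limit $r\to\infty$. Moreover,
$\Lambda_0'(1)=-\varphi(t_0)<0$. So there is a fixed $r_1<1$ such that, for large $d$,
\[
  \frac{\Lambda(r)-\Lambda(1)}{1-1/r}\le-c\qquad\text{for all } r\ge r_1,\ r\ne1 .
\]
For $r<r_1$ we only use $|\Lambda(r)-\Lambda(1)|\le C/r$.

The region $r<r_1$ is negligible because $K$ is convex and contains the origin. Consider a ray that leaves $K$ before
radius $r_1$. Its part with $r<r_1$ contributes at most $2r_1^{d-1}$ to
$\int r^{-1}\dd|\nu|$, per unit of $\sigma$-measure. Its part with $r_1\le r\le1$ lies
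outside $K$, and contributes at least $1/(2d)$ to $D$. Therefore
\[
  \int_{r<r_1}r^{-1}\dd|\nu|\le4d\,r_1^{d-1}D=o(D),
\]
and $\E_uL\le-cD+o(D)$.
\end{pf}
This completes the proof of Theorem~\ref{fraction-thm}.
\end{pf}

\section{Conclusion and Open Questions}

In the plane, a region can save area by letting its halving chords miss a common
center. Theorem~\ref{main-thm} shows that in high dimensions no choice of hyperplanes saves
any volume.

The main gap concerns low dimensions. Our argument gives no useful value of $d_0$,
and we have not settled the problems of Santal\'o and P\'olya for $3\le d<d_0$. The
perturbation in Appendix~\ref{three-sec} violates Theorem~\ref{main-thm} for $d=3$, is
neutral to second order for $d=4$, and satisfies it for $d\ge5$. Does the ball maximize
$\E_uM_K(u)^2$ for all $d\ge5$?

In Theorem~\ref{fraction-thm} the dimension depends on $v$. A bound that is uniform as
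$v\to0$ would prove the full convex body isoperimetric conjecture in high dimensions. One may
also ask whether the exponent $2$ in Theorem~\ref{main-thm} can be raised to $d$ for convex bodies. The mean of
$M_K^d$ is invariant under volume-preserving affine maps, so this would be a version of Busemann's inequality without a
center.

Finally, our method says nothing about the planar minimum of $A/h^2$, or about the
geometric dilation of finite point sets, which was the original motivation
in~\cite{degkr}.

\begin{thebibliography}{99}

\bibitem{auerbach} H.~Auerbach. Sur un probl\`eme de M.~Ulam concernant l'\'equilibre des corps
flottants. \emph{Studia Math.} 7 (1938), 121--142.

\bibitem{bl} A.~Baernstein II and M.~Loss. Some conjectures about $L^p$ norms of $k$-plane
transforms. \emph{Rend. Sem. Mat. Fis. Milano} 67 (1997), 9--26.

\bibitem{berry} J.~Berry, E.~Bongiovanni, W.~Boyer, et al. The convex body isoperimetric
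conjecture. \emph{Rose-Hulman Undergrad. Math. J.} 18 (2017).

\bibitem{besicovitch} A.~S. Besicovitch. On Kakeya's problem and a similar one.
\emph{Math. Z.} 27 (1928), 312--320.

\bibitem{bs} J.~Bokowski and E.~Sperner, Jr. Zerlegung konvexer K\"orper durch minimale
Trennfl\"achen. \emph{J. Reine Angew. Math.} 311/312 (1979), 80--100.

\bibitem{borell} C.~Borell. Convex measures on locally convex spaces. \emph{Ark. Mat.} 12
(1974), 239--252.

\bibitem{busemann} H.~Busemann. Volume in terms of concurrent cross-sections.
\emph{Pacific J. Math.} 3 (1953), 1--12.

\bibitem{cfg} H.~T. Croft, K.~J. Falconer, and R.~K. Guy. \emph{Unsolved Problems in
Geometry}. Springer, 1991.

\bibitem{df} P.~Diaconis and D.~Freedman. Asymptotics of graphical projection pursuit.
\emph{Ann. Statist.} 12 (1984), 793--815.

\bibitem{degkr} A.~Dumitrescu, A.~Ebbers-Baumann, A.~Gr\"une, R.~Klein, and G.~Rote. On the
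geometric dilation of closed curves, graphs, and point sets. \emph{Comput. Geom.} 36 (2006),
16--38. arXiv:math/0407135.

\bibitem{efknt} L.~Esposito, V.~Ferone, B.~Kawohl, C.~Nitsch, and C.~Trombetti. The longest
shortest fence and sharp Poincar\'e--Sobolev inequalities. \emph{Arch. Ration. Mech. Anal.}
206 (2012), 821--851.

\bibitem{falconer} K.~J. Falconer. Continuity properties of $k$-plane integrals and
Besicovitch sets. \emph{Math. Proc. Cambridge Philos. Soc.} 87 (1980), 221--226.

\bibitem{fp} N.~Fusco and A.~Pratelli. On a conjecture by Auerbach. \emph{J. Eur. Math. Soc.}
13 (2011), 1633--1676.

\bibitem{klartag} B.~Klartag. Logarithmic bounds for isoperimetry and slices of convex sets.
\emph{Ars Inven. Anal.} (2023), Paper No.~4.

\bibitem{ll} E.~H. Lieb and M.~Loss. \emph{Analysis}, 2nd edition. American Mathematical
Society, 2001.

\bibitem{mm} E.~Makai, Jr. and H.~Martini. The cross-section body, plane sections of convex
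bodies and approximation of convex bodies, I. \emph{Geom. Dedicata} 63 (1996), 267--296.

\bibitem{marstrand} J.~M. Marstrand. Packing planes in $\R^3$. \emph{Mathematika} 26 (1979),
180--183.

\bibitem{os} D.~M. Oberlin and E.~M. Stein. Mapping properties of the Radon transform.
\emph{Indiana Univ. Math. J.} 31 (1982), 641--650.

\bibitem{ov} F.~Otto and C.~Villani. Generalization of an inequality by Talagrand and links
with the logarithmic Sobolev inequality. \emph{J. Funct. Anal.} 173 (2000), 361--400.

\bibitem{pal} J.~P\'al. Ein Minimumproblem f\"ur Ovale. \emph{Math. Ann.} 83 (1921), 311--319.

\bibitem{polya} G.~P\'olya. Aufgabe 283. \emph{Elem. Math.} 13 (1958), 40--41.

\bibitem{ros} A.~Ros. The isoperimetric problem. In \emph{Global Theory of Minimal Surfaces},
Clay Math. Proc. 2 (2005), 175--209.

\bibitem{sudakov} V.~N. Sudakov. Typical distributions of linear functionals in
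finite-dimensional spaces of high dimension. \emph{Soviet Math. Dokl.} 19 (1978), 1578--1582.

\bibitem{weinberger} H.~F. Weinberger. An isoperimetric inequality for the $N$-dimensional
free membrane problem. \emph{J. Rational Mech. Anal.} 5 (1956), 633--636.

\end{thebibliography}

\appendix

\section{Proof of the Error Bound in Claim~\ref{error-clm}}\label{sphere-sec}

We have $\hat e_u(\xi)=e^{-i\xi t/2}\bigl(\hat\nu_u(\xi)+\psi_u(\xi)\bigr)$, where
\[
  \psi_u(\xi)=\int e^{i\xi\sqrt d\,x\cdot u}\chi_\xi(r)\dd\nu,\qquad
  \chi_\xi(r)=e^{-i\xi t(r^2-1)/2}-1 .
\]
We estimate the contributions of $\hat\nu_u$ and $\psi_u$ to $N_1(u)$ separately. By
(\ref{radial-equ}) we have $\mu\{r>2\}\le2D$. H\"older's inequality and
Claim~\ref{small-clm} then give
\begin{equation}\label{first-equ}
  \int|r-1|\dd|\nu|\le2D+\int_{r>2}r\dd\mu\le CD^{3/4}.
\end{equation}

{\bf The term $\hat\nu_u$.} By the Cauchy--Schwarz inequality, the square of its
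contribution is at most
\[
  CN(u)^2+C\int|\hat\nu_u(\xi)|^2\xi^{-2}\dd\xi .
\]
The first summand has mean $o(D)$ by Lemma~\ref{key-lem}. By Lemma~\ref{energy-lem} with
$\alpha=-1$, the mean of the second is at most $C\int_0^\infty G_s(\nu)s^{-3/2}\dd s$. The
range $s\ge1$ contributes $o(D)$ by Lemma~\ref{key-lem}. For $s\le1$, we combine
(\ref{sphere-equ}), the first inequality in (\ref{project-equ}), and (\ref{first-equ}):
\[
  G_s(\nu)\le Cs\,\bigl(D(D+1/d)+D^{3/2}\bigr).
\]
So this range also contributes $o(D)$.

{\bf The term $\psi_u$ for $|\xi|\le1$.} Here
\[
  |\chi_\xi(r)|\le\min\bigl(2,\,C|\xi|\,|r^2-1|\bigr)\le C|\xi|^{1/2}|r-1| .
\]
By (\ref{first-equ}), $|\psi_u(\xi)|\le C|\xi|^{1/2}D^{3/4}$ for every $u$. The square of the
contribution is therefore at most $CD^{3/2}$.

{\bf The term $\psi_u$ for $|\xi|\ge1$.} Here $|\chi_\xi(r)|\le C|\xi|\min(1,|r-1|)$. The
positive measure $\lambda=\min(1,|r-1|)\,|\nu|$ has mass at most $2D$, and
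\[
  \E_u|\psi_u(\xi)|^2\le C\xi^2\iint\bigl|\hat p(\xi|x-y|)\bigr|\dd\lambda(x)\dd\lambda(y).
\]
By the Cauchy--Schwarz inequality and (\ref{decay-equ}), the mean square of the contribution is at most
\[
  C\,\E_u\int_{|\xi|\ge1}|\psi_u(\xi)|^2\xi^4\dd\xi\le CJ_7(\lambda).
\]
Finally, $\lambda\le\mu+\mu_B$, so (\ref{riesz-equ}) gives, for every $x$,
\[
  \int|x-y|^{-7}\dd\lambda(y)\le(2D)^{1/2}\Bigl(\int|x-y|^{-14}\dd\lambda(y)\Bigr)^{1/2}\le CD^{1/2}.
\]
Hence $J_7(\lambda)\le CD^{3/2}$. Since $D\to0$, the claim follows.\hfill$\Box$

\section{Analysis of a Perturbed Ball}\label{three-sec}

Fix any $d\ge3$ and a nonzero spherical harmonic $Y$ of degree three. For small $\eps$, the body
$K_\eps$ with radial function $(1+d\eps Y)^{1/d}$ is smooth and strictly convex, and it
has volume $\kappa_d$. Let $S_u(t)$ be the area of its section by $\{x\cdot u=t\}$, divided by
$\kappa_{d-1}$. This function is smooth in $(\eps,u,t)$ for small $\eps$ and $t$.

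Write $\langle\cdot\rangle_u$ for the mean over unit vectors $\theta\perp u$. Since $Y$ is
odd,
\[
  S_u(0)=1-\frac{d-1}2\,\eps^2\langle Y^2\rangle_u+O(\eps^3).
\]
The Funk--Hecke formula gives
\[
  \bigl\langle Y(\sqrt{1-t^2}\,\theta+tu)\bigr\rangle_u=\frac{(d+2)t^3-3t}{d-1}\,Y(u).
\]
Therefore $S_u'(0)=-3\eps Y(u)+O(\eps^2)$. Moreover, $S_u''(0)=-(d-1)+O(\eps)$. The maximum of
$S_u$ is attained at $t=O(\eps)$, and it equals
\[
  S_u(0)+\frac{9\eps^2Y(u)^2}{2(d-1)}+O(\eps^3).
\]
Squaring and averaging yields
\[
  \frac{\E_uM_{K_\eps}(u)^2}{\kappa_{d-1}^2}
  =1+(d-1)\Bigl(\frac9{(d-1)^2}-1\Bigr)\eps^2\int Y^2\dd\sigma+O(\eps^3).
\]
The coefficient of $\eps^2$ is positive for $d=3$, zero for $d=4$, and negative for $d\ge5$.
In particular, $d_0\ge4$ in Theorem~\ref{main-thm}.\hfill$\Box$

\end{document}
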